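\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Two weight boundedness on metric spaces]{A two weight theorem for singular integrals on metric spaces with ball testing and no energy side condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ and $\omega$ be positive Borel measures, finite on balls, on a geometrically doubling metric space. Common point masses are allowed. Let $T$ be a singular integral whose kernel has Taylor expansions of high enough order in some finite dimensional space of functions obeying a H\"older estimate and a doubling estimate. We prove that $T$ maps $L^2(\sigma)$ to $L^2(\omega)$ once the $A_2$ condition holds off the diagonal and $T$, $T^*$ satisfy the testing conditions on balls. No energy, pivotal or doubling condition is placed on the measures.

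The theorem applies to smooth singular integrals on every homogeneous group and on every compact Carnot--Carath\'eodory manifold. It also applies to imaginary powers of divergence form operators with measurable coefficients near the identity. Conversely, $A_2$ is necessary for a class of elliptic kernels. In particular we characterize the two weight inequality for the Cauchy--Szeg\H{o} kernel on the Heisenberg group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Sawyer, Shen and Uriarte-Tuero \cite{SSU} proved a two weight $T1$ theorem for fractional singular integrals on $\R^n$ under energy side conditions. On spaces of homogeneous type, Duong, Li, Sawyer, Vempati, Wick and Yang \cite{DLSVWY} proved such a theorem under pivotal side conditions. Here we obtain a $T1$ theorem on metric spaces that needs neither. In their place we make a hypothesis on the kernel alone, and we verify it in three general settings.

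Throughout, $(X,\rho)$ is a geometrically doubling metric space: each ball is covered by a fixed number of balls of half the radius. Balls are open, and $bB(x,r)=B(x,br)$. The hypothesis on the kernel rests on the following notion.

\begin{definition}
A \emph{polynomial system} on $X$ is a finite dimensional space $\cP$ of real functions containing the constants, with seminorms $[\,\cdot\,]_{x,r}$ ($x\in X$, $r>0$) that vanish exactly on the constants and satisfy, for some $C,\delta,\nu>0$,
\begin{gather}
|p(y)-p(x)|\le [p]_{x,r}\qquad\text{if }\rho(x,y)<r,\label{P1}\\
C^{-1}\Big(\frac rR\Big)^{\nu}[p]_{y,R}\le [p]_{x,r}\le C\Big(\frac rR\Big)^{\delta}[p]_{y,R}\qquad\text{if }r\le R,\ \rho(x,y)\le R.\label{P2}
\end{gather}
\end{definition}

The right inequality in \eqref{P2} is a H\"older estimate. The left one is a doubling estimate, that is, a quantitative form of unique continuation.

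\begin{example}
The polynomials of degree at most $N$ on $\R^n$ form a polynomial system, with $[p]_{x,r}=\osc_{B(x,r)}p$. So do their compositions with a fixed biLipschitz map. No algebraic structure or differentiability is required. In Section \ref{s:examples} we use entire solutions of $(\operatorname{div}A\nabla)^Np=0$ with $A$ only measurable.
\end{example}

Informally, our result says the following. Suppose a kernel has a singularity of order $d$ and can be expanded in a polynomial system to an order greater than $d$. Then $A_2$ and testing on indicators of balls imply the two weight inequality, for all pairs of measures. The polynomial system does not appear in the conditions to be checked on the measures.

The subject goes back to Nazarov, Treil and Volberg \cite{NTV2}, who treated the Hilbert transform under pivotal conditions. Those conditions were removed in \cite{LSSU,La}, and Hyt\"onen \cite{Hy} admitted common point masses. The higher dimensional theorems of \cite{SSU} and of Lacey and Wick \cite{LW} retain side conditions, and the energy conditions can fail for a bounded Riesz transform \cite{Sa}. Very recently Li, Shen, Volberg and Wick \cite{LSVW} proved the $T1$ theorem for the vector Riesz transform on $\R^n$, and they also discuss its fractional versions. An $L^p$ theorem followed in \cite{LSSW}. These proofs reduce matters to testing on polynomials. The polynomial tests are then obtained by induction on the dimension of semialgebraic sets, with the normal component of the Riesz kernel controlling a positive operator near a smooth graph. Neither tool is available in our setting. As far as we know, all earlier two weight $T1$ theorems for the three classes in Theorem \ref{examples} below carry a side condition on the measures.

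The main ingredients of our proof are
\begin{enumerate}
\item a class of model operators, in which the evaluation of a Taylor expansion at a point is replaced by a nearby linear functional;
\item a perturbation of these functionals that annihilates a given polynomial $v$, and so lowers the dimension of the space on which one has to test;
\item a stopping time that makes this perturbation a bounded operator by $A_2$ alone, while discarding only a small part of $v$;
\item the construction of polynomial systems for H\"ormander vector fields and for rough elliptic operators.
\end{enumerate}

\begin{remark}
Several parts of the argument are adapted from earlier work. The reduction to polynomial testing in Sections \ref{s:NTV} and \ref{s:below} follows the plan of \cite{LSVW}. That plan combines weighted Alpert projections \cite{RSW}, a corona defined by comparing a cube with its ancestors, and the matrix embedding theorem of Culiuc and Treil \cite{CT}. Lemma \ref{easy}, and the idea of truncating the operator near the zeros of the test polynomial, also have counterparts in \cite{LSVW}. Good cubes and surgery come from \cite{NTV1}. We prove all of these in the form needed here. Items (1)--(4) are the new part.
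\end{remark}

\section{Statements of results}

\subsection{Singular integrals with Taylor expansions}

A \emph{gauge of order} $d>0$ is a Borel function $\lambda:X\times(0,\infty)\to(0,\infty)$ such that
\begin{equation}\label{gauge}
C^{-1}\lambda(x,r)\le\lambda(y,R)\le C(R/r)^d\lambda(x,r)\qquad\text{if }r\le R,\ \rho(x,y)\le R.
\end{equation}
Examples are $r^{n-\alpha}$, and $\mu(B(x,r))$ for a doubling measure $\mu$. We write $\lambda(B)=\lambda(x,r)$ for $B=B(x,r)$.

Given a polynomial system, put $\|p\|_{x,r}=|p(x)|+[p]_{x,r}$. For $P\in\cP\otimes\cP$, let $\|P\|_{x,r;y,t}$ be the supremum of $|(\xi\otimes\zeta)P|$ over functionals $\xi$ and $\zeta$ of norm at most one with respect to $\|\cdot\|_{x,r}$ and $\|\cdot\|_{y,t}$. If the seminorms are oscillations, this is comparable to the supremum of $|P|$ on $B(x,r)\times B(y,t)$.

\begin{definition}
A function $K(x,y)$, $x\ne y$, is a \emph{Taylor kernel} for $\lambda$ if there are a polynomial system $\cP$, an exponent $\kappa>d$ and a Borel map $(x,y)\mapsto P_{x,y}\in\cP\otimes\cP$ such that $K(x,y)=P_{x,y}(x,y)$ and, with $R=\rho(x,y)$,
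\begin{gather}
\|P_{x,y}\|_{x,R;y,R}\le \frac{C}{\lambda(x,R)},\label{K1}\\
\|P_{x',y}-P_{x,y}\|_{x,r;y,R}+\|P_{x,y'}-P_{x,y}\|_{x,R;y,r}\le\Big(\frac rR\Big)^{\kappa}\frac{C}{\lambda(x,R)}\label{K2}
\end{gather}
whenever $\rho(x,x'),\rho(y,y')\le r\le R/4$.
\end{definition}

Thus \eqref{K2} is Whitney's compatibility condition for Taylor polynomials. Complex and vector kernels are treated componentwise.

\subsection{Ball testing conditions}

Let $\sigma$ and $\omega$ be positive Borel measures that are finite on balls. For $a>0$ and $f$ of bounded support put
\[
T^af(x)=\int_{\rho(x,y)\ge a}K(x,y)f(y)\,d\sigma(y).
\]
Let $\mathfrak N_a$ be the norm of $T^a$ from $L^2(\sigma)$ to $L^2(\omega)$. The adjoint $T^{a*}$ integrates in $x$ against $\omega$. Let $\mathfrak T_a$ and $\mathfrak T_a^*$ be the best constants such that, for all balls $B$,
\[
\int_B|T^a\one_B|^2d\omega\le\mathfrak T_a^2\,\sigma(B),\qquad \int_B|T^{a*}\one_B|^2d\sigma\le(\mathfrak T_a^*)^2\,\omega(B).
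\]
Clearly $\mathfrak T_a,\mathfrak T_a^*\le\mathfrak N_a$. The same symbols without subscript denote suprema over $a$.

\subsection{The $A_2$ condition}

Let $\pi$ be the restriction of $\omega\times\sigma$ to the complement of the diagonal, and set
\[
A_2=\sup_B\frac{\pi(B\times B)}{\lambda(B)^2}.
\]
If there are no common point masses, the numerator is just $\omega(B)\sigma(B)$. No Poisson tails are involved.

\subsection{Statement of the Theorems}

\begin{theorem}\label{main}
Let $K$ be a Taylor kernel for a gauge $\lambda$ on a geometrically doubling metric space. Let $\sigma$ and $\omega$ be positive Borel measures that are finite on balls.
\begin{enumerate}
\item For every $a>0$,
\begin{equation}\label{T1}
\mathfrak N_a\le C\big(\sqrt{A_2}+\mathfrak T_a+\mathfrak T_a^*\big),
\end{equation}
where $C$ does not depend on $a$, $\sigma$ or $\omega$.
\item Conversely, suppose $K$ is a finite vector of Taylor kernels with $|K(x,y)|\ge c/\lambda(x,\rho(x,y))$. Suppose also that for some $c>0$,
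\begin{equation}\label{sum}
\sum_i\lambda(z_i,t)^2\le C(t/r)^{c}\lambda(z,r)^2
\end{equation}
whenever $t\le r$ and $\{z_i\}$ is a $t$-separated subset of $B(z,r)$. Then $\sqrt{A_2}\le C\mathfrak N$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{examples}
Inequality \eqref{T1} holds, for all $a$, $\sigma$ and $\omega$, in each of the following settings.
\begin{enumerate}
\item[(a)] $X$ is a homogeneous group of homogeneous dimension $\mathsf Q$, with a left invariant homogeneous distance, and $\lambda=r^{\mathsf Q-\alpha}$ with $0\le\alpha<\mathsf Q$. The kernel satisfies
\[
|D_xD'_yK(x,y)|\le C_{D,D'}\,\rho(x,y)^{\alpha-\mathsf Q-\deg D-\deg D'}
\]
for all homogeneous left invariant differential operators $D,D'$.
\item[(b)] $X$ is a compact connected manifold, $\rho$ is the Carnot--Carath\'eodory distance of finitely many smooth vector fields $Y_i$ satisfying H\"ormander's condition, and $\lambda(x,r)$ is the volume of $B(x,r)$. For all words $\beta,\gamma$ in these fields,
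\[
|Y_x^\beta Y_y^\gamma K(x,y)|\le C_{\beta,\gamma}\,\rho(x,y)^{-|\beta|-|\gamma|}\lambda(x,\rho(x,y))^{-1}.
\]
\item[(c)] $X=\R^n$ with $n\ge2$, $\lambda=r^{n-\alpha}$ with $0\le\alpha<n$, and
\[
K(x,y)=\int_0^\infty\varphi(t)\,t^{\alpha/2-1}h_t(x,y)\,dt,\qquad\varphi\in L^\infty.
\]
Here $h_t$ is the heat kernel of $\cL=-\operatorname{div}A\nabla$, where $A$ is real, symmetric and measurable, and $\|A-I\|_\infty\le\epsilon_n$ for a dimensional constant $\epsilon_n>0$.
\end{enumerate}
\end{theorem}

Case (a) contains the Riesz transforms on all stratified groups and the smooth parabolic singular integrals. For the Euclidean Riesz transform, together with \cite[Lemma 2.1]{LSVW}, which derives $A_2$ from testing, it recovers the main theorem of \cite{LSVW}. Case (b) does not assume equiregularity. By \cite{NRSW} it contains the Szeg\H{o} kernel of every smoothly bounded pseudoconvex domain of finite type in $\mathbb C^2$. Case (c) contains the kernels of the operators $\cL^{i\tau}$, although solutions of $\cL u=0$ need not even be Lipschitz.

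In case (a), condition \eqref{sum} holds when $\alpha<\mathsf Q/2$. This gives complete characterizations, of which we record one.

\begin{corollary}
Let $K$ be the convolution kernel on the Heisenberg group $\mathbb H^n$ given by the Cauchy--Szeg\H{o} function $(|z|^2+it)^{-n-1}$. Then $\mathfrak N\approx\sqrt{A_2}+\mathfrak T+\mathfrak T^*$ for all pairs of positive Radon measures.
\end{corollary}

\begin{remark}
The theorems of \cite{SSU,DLSVWY} allow less regular kernels, at the price of their side conditions. We make no claim about kernels that have no expansion of order greater than $d$. We prove the necessity of $A_2$ only under the hypotheses of Theorem \ref{main}(2).
\end{remark}

\begin{problem}
Does (c) remain true for all uniformly elliptic $A$? We use the smallness of $A-I$ to construct the polynomial system, and in particular for the left inequality in \eqref{P2}.
\end{problem}

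\section{Proof of Theorem \ref{main}}\label{s:proof}

In this section we reduce part (1) to two propositions, which are proved in Sections \ref{s:NTV}--\ref{s:control}. Part (2) is proved in Section \ref{s:nec}.

We take $K$ real, and decrease $\delta$ so that $\delta\le\min(\kappa,\nu/2)$. We write $\|\cdot\|_\sigma$ and $\|\cdot\|_\omega$ for the $L^2$ norms. By \eqref{P2} and \eqref{gauge}, the seminorms and the gauge change by bounded factors when the radius changes by a bounded factor or the center moves by a bounded multiple of the radius. We use this without comment.

\subsection{Annuli, Whitney balls and localization}

Call an operator \emph{annular} if, for some $t>0$, its kernel is bounded by $C\lambda(x,t)^{-1}\one_{\{t\le\rho(x,y)\le Ct\}}$. Then
\begin{equation}\label{ann}
\text{annular operators have norm }\lesssim\sqrt{A_2}.
\end{equation}
Indeed, the support of the kernel is covered by the squares $B\times B$ of a boundedly overlapping family of balls of radius comparable to $t$. On each square the Hilbert--Schmidt norm is $\lesssim\sqrt{A_2}$.

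In this subsection $T$ is any operator whose kernel $k$ is bounded by $C/\lambda(x,\rho(x,y))$ and vanishes when $\rho(x,y)$ is less than some positive number. Let $\mathfrak t=\mathfrak t(T)$ be the best constant such that, for all balls,
\[
\|\one_BT\one_{5B}\|_\omega\le\mathfrak t\,\sigma(5B)^{1/2},
\]
and let $\mathfrak t^*$ be the dual constant. Note that $\mathfrak t(T^a)\le\mathfrak T_a$.

\begin{remark}
Only $\mathfrak t$ and $\mathfrak t^*$ are used below. Hence balls may be replaced in Theorem \ref{main} by any family of Borel sets such that every ball $B$ has $B\subset Q\subset bB$ for some $Q$ in the family, with $b$ fixed. The quasicubes of \cite{SSU} are an example. To see this, cover $B$ by boundedly many smaller balls $B'$ with $2B'\subset Q\subset5B$, and apply \eqref{ann} to $\one_{B'}T\one_{5B\setminus Q}$.
\end{remark}

A function $\Psi:X\to[0,\infty)$ is \emph{admissible} if its Lipschitz constant is at most $1/100$. Let $T_\Psi$ be the operator with kernel
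\[
k(x,y)\one_{\{\rho(x,y)<\min(\Psi(x),\Psi(y))\}}.
\]
Thus $(T_\Phi)_\Psi=T_{\min(\Phi,\Psi)}$.

For each $t\in2^{\mathbb Z}$ choose a maximal $t/2$-separated subset of $\{t\le\Psi<2t\}$, and take the balls of radius $t$ about its points. These are the \emph{Whitney balls} $B_i=B(x_i,t_i)$ of $\Psi$. The balls $\frac12B_i$ cover $\{\Psi>0\}$. On $5B_i$ we have $0.9t_i\le\Psi\le3t_i$, so the balls $5B_i$ have bounded overlap. On $B_i$, the difference between $T_\Psi h$ and $T(h\one_{5B_i})$ is given by an annular operator. Therefore
\begin{equation}\label{whit}
\|\one_{B_i}T_\Psi h\|_\omega\le\|\one_{B_i}T(h\one_{5B_i})\|_\omega+C\sqrt{A_2}\,\|h\one_{5B_i}\|_\sigma,
\end{equation}
and in particular
\begin{equation}\label{whit1}
\|T_\Psi1\|_\omega\lesssim(\mathfrak t+\sqrt{A_2})\,\sigma(\{\Psi>0\})^{1/2}.
\end{equation}

\begin{lemma}\label{local}
Let $B=B(z,r)$, and let $\Phi'\ge(\rho(\cdot,z)-3r)_+/100$ be admissible. Let $S$ be the operator $T-T_{\Phi'}$, taken with respect to the restrictions of $\sigma$ and $\omega$ to $5B$. Then $\mathfrak t(S)\lesssim\mathfrak t(T)+\sqrt{A_2}$, and similarly for $\mathfrak t^*$.
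\end{lemma}

\begin{proof}
Given $B'=B(z',r')$, put
\[
\Psi=\tfrac1{100}\min\big\{(5r-\rho(\cdot,z))_+,\ (5r'-\rho(\cdot,z'))_+\big\}.
\]
Then $\{\Psi>0\}=5B\cap5B'$. So $S_\Psi1=T_\Psi1-T_{\min(\Psi,\Phi')}1$ is unaffected by the restriction of the measures, and \eqref{whit1} gives the desired bound for it.

If the kernel of $S-S_\Psi$ is nonzero at $(x,y)$, then $\Psi(x),\Phi'(x)\le2\rho(x,y)$. Let $x\in B'\cap5B$ and $y\in5B'\cap5B$. If the minimum defining $\Psi(x)$ is the second term, then $\rho(x,y)\approx r'$. Otherwise $\max(\Psi(x),\Phi'(x))\ge r/100$, and $\rho(x,y)\approx r$. Now apply \eqref{ann}.
\end{proof}

\subsection{Model operators}

Let $\Phi$ be admissible with $\inf\Phi>0$. A \emph{$\Phi$-evaluation} is a Borel map $x\mapsto e_x\in\cP^*$ such that
\begin{equation}\label{eval}
|e_x(p)-p(x)|\le C_1[p]_{x,\Phi(x)},\qquad x\in X,\ p\in\cP.
\end{equation}
Write $e(p)$ for the function $x\mapsto e_x(p)$, and $\cP_e$ for the space of all such functions. This space contains the constants. Its dimension is the \emph{rank} of $e$.

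For $v\in\cP_e$, let $[v]_{x,r}$ denote the infimum of $[p]_{x,r}$ over all $p$ with $e(p)=v$. These quotient seminorms satisfy \eqref{P2} and vanish only on constants. By \eqref{P1} and \eqref{eval},
\begin{equation}\label{osc}
|v(y)-v(x)|\lesssim[v]_{x,r}\qquad\text{if }r\ge\max(\rho(x,y),\Phi(x)).
\end{equation}

\begin{definition}
A \emph{model operator} acts between two finite measures of bounded support, and has kernel
\[
k(x,y)=(e'_x\otimes e_y)(P_{x,y})\,\one_{\{\rho(x,y)\ge\min(\Phi(x),\Phi(y))\}},
\]
where $e$ and $e'$ are $\Phi$-evaluations.
\end{definition}

The definition is symmetric in the two variables. Implied constants may now depend on $C_1$, but never on $\Phi$ or on the measures.

\begin{lemma}\label{kernel}
A model kernel satisfies $|k(x,y)|\lesssim1/\lambda(x,\rho(x,y))$. If $r\ge\Phi(y)$ and $R=\rho(x,y)\ge4r$, then there is $v\in\cP_e$ such that, for $\rho(y,y')\le r$,
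\[
|k(x,y')-v(y')|\lesssim\frac{(r/R)^\kappa}{\lambda(x,R)},\qquad|k(x,y')-k(x,y)|\lesssim\frac{(r/R)^\delta}{\lambda(x,R)}.
\]
The same holds in the first variable, with $\cP_{e'}$.
\end{lemma}

\begin{proof}
By \eqref{eval}, the functional $e_{y'}$ has norm $\lesssim1$ with respect to $\|\cdot\|_{y,r}$ whenever $r\gtrsim\max(\rho(y,y'),\Phi(y))$. The same is true of $e'$. So the size bound follows from \eqref{K1}.

For the rest, the cutoff equals one at $(x,y')$. Take $v(y')=(e'_x\otimes e_{y'})(P_{x,y})$. The first estimate follows from \eqref{K2}. Since $[v]_{y,R}\lesssim1/\lambda(x,R)$, the second follows from the first together with \eqref{osc} and \eqref{P2}.
\end{proof}

In particular a model operator $T$ has finite norm $\|T\|$. Its \emph{polynomial testing constant} $\mathfrak p\le\|T\|$ is the best constant in
\[
\|\one_BT(v\one_{5B})\|_\omega\le\mathfrak p\,\|v\one_{5B}\|_\sigma,\qquad v\in\cP_e.
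\]
The dual constant $\mathfrak p^*$ is defined using $\cP_{e'}$.

\begin{proposition}\label{poly}
Every model operator satisfies $\|T\|\lesssim\sqrt{A_2}+\mathfrak p+\mathfrak p^*$.
\end{proposition}

\begin{proposition}\label{ind}
Every model operator satisfies $\|T\|\lesssim\sqrt{A_2}+\mathfrak t+\mathfrak t^*$.
\end{proposition}

Proposition \ref{ind} implies \eqref{T1}. Indeed, given $B=B(z,r)$, apply Lemma \ref{local} to $T^a$ with $\Phi'=\max\{a,(\rho(\cdot,z)-3r)/100\}$. The resulting $S$ is a model operator, with $e=e'$ the true point evaluations, and its kernel agrees with that of $T^a$ on $B\times B$. So $\one_BT^a\one_B$ obeys the bound \eqref{T1}, and we let $r\to\infty$. Note for later use that the bound for $\one_BT^a\one_B$ requires testing only on balls of radius at most $r$ contained in $5B$.

\section{Necessity of the $A_2$ condition}\label{s:nec}

Lemma \ref{kernel}, applied with the true evaluations and a small constant $\Phi$, shows that $K$ satisfies the usual H\"older estimates in both variables.

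Fix $B=B(z,r)$ and $t=2^{-m}r$ with $m\ge0$. Let $\{z_i\}$ be a maximal $c_0t$-separated subset of $B$, where $c_0$ is a small constant, and put $B_i=B(z_i,c_0t)$. Suppose $B_i\times B_j$ contains a pair with $t\le\rho(x,y)<2t$. By ellipticity and the H\"older estimates, there is a unit vector $u$ with $u\cdot K\gtrsim1/\lambda(B_i)$ on $B_i\times B_j$. Applying $T^{t/2}$ to $\one_{B_j}$ gives
\[
\omega(B_i)\sigma(B_j)\lesssim\mathfrak N^2\lambda(B_i)^2.
\]
Each $i$ occurs with boundedly many $j$. So by \eqref{sum}, the pairs in $B\times B$ with $t\le\rho<2t$ have $\pi$-measure $\lesssim2^{-cm}\mathfrak N^2\lambda(B)^2$. Summing in $m$ proves Theorem \ref{main}(2).

\section{Preliminaries of NTV type}\label{s:NTV}

We begin the proof of Proposition \ref{poly}. After multiplying $\omega$ by a constant, we may assume $\sqrt{A_2}+\mathfrak p+\mathfrak p^*\le1$. Let $X_0$ be a ball carrying both measures. Fix $\ell_0>\operatorname{diam}X_0+\sup_{X_0}\Phi$, and put $\ell_k=2^{-k}\ell_0$.

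\subsection{Random grids}

We use a standard random partition (compare \cite{CKR}). For $k\ge1$ list a maximal $\ell_k/4$-separated subset $z_1,z_2,\dots$ of $X_0$. Choose $u_k\in[\ell_k/4,\ell_k/2]$ uniformly and independently, and assign $x\in X_0$ to the first $z_i$ with $\rho(x,z_i)<u_k$. Let $\cD_k$ be the common refinement of the first $k$ of these partitions, and let $\cD_0=\{X_0\}$.

The members of $\cD_k$ are the \emph{cubes of level $k$}. They have diameter at most $\ell_k$. Cubes of different levels are regarded as distinct, and inclusions between cubes of one grid refer to the tree order. For $Q\in\cD_k$ fix $z_Q\in Q$ and put $\lambda(Q)=\lambda(z_Q,\ell_k)$.

The $m$-th partition can split $B(x,t)\cap X_0$ only if $|\rho(x,z_i)-u_m|\le t$ for some $i$. If $t\le\ell_m$, only boundedly many $i$ are relevant. Summing over $m\le k$ gives
\begin{equation}\label{cut}
\operatorname{Prob}\big(B(x,t)\text{ meets two cubes of }\cD_k\big)\lesssim t/\ell_k.
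\end{equation}
We need only finitely many $k$ and $t$. So the $u_k$ may be drawn from fine finite progressions, and no question of measurability arises.

Call $Q\in\cD_k$ \emph{terminal} if $\sup_Q\Phi\ge\ell_k$. Children of terminal cubes are terminal, and the top cube is not. We stop the grid at a fixed level where all cubes are terminal.

Take two independent grids $\cD^\sigma$ and $\cD^\omega$. Let $\mathsf E_k$ be the orthogonal projection of $L^2(\sigma)$ onto the functions that agree with some member of $\cP_e$ on each nonterminal cube of $\cD^\sigma_k$. These projections increase to the identity. Put
\[
\mathsf D_k=\mathsf E_{k+1}-\mathsf E_k,\qquad\triangle_Q=\one_Q\mathsf D_k\quad(Q\in\cD_k^\sigma).
\]
Then $\triangle_Q=0$ if $Q$ is terminal, and the range of $\triangle_Q$ is always orthogonal to $\cP_e$. We use the same notation in $L^2(\omega)$, with $\cD^\omega$ and $\cP_{e'}$.

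\subsection{Good cubes and the size splitting}

Fix $0<\varepsilon<1/2$ so small that
\[
\kappa'\equiv\kappa-\varepsilon(\kappa+d)>\max\{d,\ \varepsilon(\delta+d)\}.
\]
Let $\br\ge30$ be an integer. A cube $J\in\cD_j^\omega$ is \emph{good} if, for every $k\le j-\br$, the ball $B(z_J,2^{-\varepsilon(j-k)}\ell_k)$ meets only one cube of $\cD^\sigma_k$. Goodness in $\cD^\sigma$ is defined symmetrically. For $L\in\cD^\sigma_l$ let
\[
\mathsf R_L=\sum\{\triangle_J:\ J\in\cD^\omega_{l+\br}\text{ good},\ J\subset L\}.
\]
These projections are mutually orthogonal, and $\mathsf R_L=0$ if $L$ is terminal. In Section \ref{s:below} we prove that, for every pair of grids,
\begin{equation}\label{below}
\sum_l\sum_{L\in\cD_l^\sigma}\|\mathsf R_LT\mathsf E_lf\|_\omega^2\le C_{\br}\|f\|_\sigma^2,\qquad f\in L^2(\sigma).
\end{equation}

\begin{proof}[Proof of Proposition \ref{poly}, assuming \eqref{below}]
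Let $\|f\|_\sigma,\|g\|_\omega\le1$. The polynomial tests on $X_0$ dispose of $\mathsf E_0f$ and $\mathsf E_0g$, so assume that both vanish. Let $f_0$ and $g_0$ be the sums of $\triangle_Qf$ and $\triangle_Jg$ over good cubes. By \eqref{cut} and independence, $\|f-f_0\|_\sigma^2$ and $\|g-g_0\|_\omega^2$ have expectation $\lesssim2^{-\varepsilon\br}$.

Expand $\av{Tf_0,g_0}=\sum_{i,j}\av{T\mathsf D_if_0,\mathsf D_jg_0}$. The terms with $j>i+\br$ sum to $\sum_{l}\sum_{L\in\cD_l^\sigma}\av{\mathsf R_LT\mathsf E_lf_0,g}$, which is bounded by \eqref{below}. The terms with $i>j+\br$ are symmetric.

For the remaining terms fix $0<\tau<1/100$. Let $\partial_i$ be the set of $x\in X_0$ such that $B(x,5\tau\ell_i)$ meets two cubes of $\cD^\sigma_{i+1}$. We claim that
\begin{equation}\label{surgery}
\|\one_{X_0\setminus\partial_i}T\mathsf D_if_0\|_\omega\le C_\tau\|\mathsf D_if_0\|_\sigma.
\end{equation}
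Cover $X_0\setminus\partial_i$ by balls $B$ of radius $\tau\ell_i$ centered at a $\tau\ell_i$-separated subset of it. Each $5B\cap X_0$ lies in one cube of level $i+1$. If that cube is terminal, then $\one_BT\one_{5B}$ is the zero operator. If it is not, then $\mathsf D_if_0$ agrees with a member of $\cP_e$ there. So $\one_BT(\one_{5B}\mathsf D_if_0)$ is controlled by $\mathfrak p$.

At $x\in B$, the rest of the contribution of the cubes $Q\in\cD_i^\sigma$ with $\rho(x,z_Q)<4\ell_i$ is annular, with constants depending on $\tau$. For the other cubes we use $\int\triangle_Qf\,d\sigma=0$ and Lemma \ref{kernel}. Their contribution is at most
\[
C\int_{\rho(x,y)\ge3\ell_i}\Big(\frac{\ell_i}{\rho(x,y)}\Big)^{\delta}\frac{|\mathsf D_if_0(y)|}{\lambda(x,\rho(x,y))}\,d\sigma(y),
\]
a geometric series of annular operators. This proves \eqref{surgery}.

Finally $|\mathsf D_jg_0|\le|\mathsf D_jg|$, and $\mathsf D_jg$ is independent of $\cD^\sigma$. By \eqref{cut}, the average of $\|\one_{\partial_i}\mathsf D_jg\|_\omega^2$ over $\cD^\sigma$ is $\lesssim\tau\|\mathsf D_jg\|_\omega^2$. Taking expectations, and then the supremum over $f$ and $g$, we obtain
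\[
\|T\|\le C_{\br,\tau}+C\big(2^{-\varepsilon\br/2}+\br\,\tau^{1/2}\big)\|T\|.
\]
Choose $\br$ large and then $\tau$ small, and absorb the last term.
\end{proof}

\subsection{Separated estimates and testing on cubes}

Until the end of Section \ref{s:below}, constants may depend on $\br$. The letters $F,I,L,Q$ denote cubes of $\cD^\sigma$, and $I_L$ is the child of $I$ that contains $L\subsetneq I$. For $Y\subset I$ put
\[
\mathsf a(Y,I)=\frac{\pi(Y\times I)}{\lambda(I)^2},\qquad\mathsf a(I)=\mathsf a(I,I)\lesssim1.
\]
Say that $h$ is \emph{cancellative at level $i$} if it vanishes on the terminal cubes of $\cD^\sigma_i$ and has $\sigma$-integral zero on the others.

\begin{lemma}\label{sep}
Let $I$ have level $k$, and let $L\subset I$ have level $k+n$ with $n\ge1$. Then
\begin{equation}\label{S1}
\|\mathsf R_LT(h\one_{I\setminus I_L})\|_\omega^2\lesssim2^{-2\kappa'n}\mathsf a(L,I)\|h\one_I\|_\sigma^2.
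\end{equation}
If $h$ is cancellative at level $k+m$ with $m\ge0$, then for some $c>0$,
\begin{equation}\label{S2}
\|\mathsf R_LT(h\one_{I\setminus I_L})\|_\omega^2\lesssim2^{-c(n+m)}\mathsf a(L,I)\|h\one_I\|_\sigma^2.
\end{equation}
Moreover, for every cube $I$ and every $v\in\cP_e$,
\begin{equation}\label{cube}
\sum_{L\subset I}\|\mathsf R_LT(v\one_I)\|_\omega^2\lesssim\|v\one_I\|_\sigma^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $J\subset I$ be a good nonterminal cube of $\cD^\omega_j$, with $j\ge k+\br$. Let $Y\subset I$ satisfy $\dist(z_J,Y)\ge2^{-\varepsilon(j-k)}\ell_k/100$, a quantity that exceeds $4\ell_j$. For $y\in Y$, Lemma \ref{kernel} and \eqref{gauge} show that on $J$ the function $k(\cdot,y)$ is within $C2^{-\kappa'(j-k)}/\lambda(I)$ of a member of $\cP_{e'}$. Since $\triangle_J$ annihilates $\cP_{e'}$ and $\omega(J)\sigma(Y)\le\pi(J\times I)$, Cauchy--Schwarz gives
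\begin{equation}\label{S0}
\|\triangle_JT(h\one_Y)\|_\omega^2\lesssim2^{-2\kappa'(j-k)}\mathsf a(J,I)\|h\one_I\|_\sigma^2.
\end{equation}
By goodness we may take $Y=I\setminus I_L$ for each $J$ occurring in $\mathsf R_L$. This proves \eqref{S1}, and also \eqref{S2} for $m=0$.

If $m\ge1$, then $I\setminus I_L$ is a union of cubes $Q$ of level $k+m$. For nonterminal $Q$, $y\in Q$ and $x\in J$ we have
\[
|k(x,y)-k(x,z_Q)|\lesssim2^{-\delta m+\varepsilon(\delta+d)n}/\lambda(I).
\]
This follows from the H\"older estimate if $\rho(x,z_Q)\ge4\ell_{k+m}$, and from the size estimate otherwise. Hence \eqref{S1} also holds with the factor $2^{-2\delta m+2\varepsilon(\delta+d)n}$. The geometric mean of the two bounds gives \eqref{S2}.

Inequality \eqref{cube} is immediate if $I=X_0$ as a set. Otherwise take the Whitney balls $B_i$ of $\Psi=\dist(\cdot,X_0\setminus I)/100$. Assign each cube $J$ occurring on the left to a ball with $z_J\in\frac12B_i$. Goodness gives $t_i\ge2^{-\varepsilon(j-k)}\ell_k/300$. So $J\subset B_i$, and \eqref{S0} applies with $Y=I\setminus5B_i$. By Bessel's inequality, the left side of \eqref{cube} is at most a constant times
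\[
\sum_i\|\one_{B_i}T(v\one_{5B_i})\|_\omega^2+\sum_{j\ge k}2^{-2\kappa'(j-k)}\mathsf a(I)\|v\one_I\|_\sigma^2\lesssim\|v\one_I\|_\sigma^2.\qedhere
\]
\end{proof}

\section{Corona decomposition and the below form}\label{s:below}

We now prove \eqref{below}. Let $\av f_I$ be the $\sigma$-average of $f$ on $I$, taken to be zero if $\sigma(I)=0$. Put
\[
b_{L,L}=\mathsf R_LT\one_L,\qquad b_{I,L}=\mathsf R_LT\one_{I\setminus I_L}\quad(I\supsetneq L).
\]
Let $f_L\in\cP_e$ be a best approximation to $f$ in $L^2(\sigma|_L)$. For $L$ of level $l$ we have
\begin{equation}\label{split}
\mathsf R_LT\mathsf E_lf=\mathsf U_Lf+\mathsf V_Lf+\mathsf A_Lf_L,
\end{equation}
where
\begin{gather*}
\mathsf U_Lf=\sum_{I\supset L}\av f_Ib_{I,L},\qquad
\mathsf V_Lf=\sum_{I\supsetneq L}\mathsf R_LT\big((\mathsf E_lf-\av f_I)\one_{I\setminus I_L}\big),\\
\mathsf A_Lv=\mathsf R_LT\big((v-\av v_L)\one_L\big).
\end{gather*}

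\subsection{The cancellative term}

Define $\mathsf H_k$ like $\mathsf E_k$, with the constants in place of $\cP_e$. On a nonterminal cube $I$ of level $k<l$,
\[
\mathsf E_lf-\av f_I=\sum_{i\ge k}(\mathsf H_{i+1}-\mathsf H_i)f-\sum_{i\ge l}\mathsf D_if.
\]
The terms with index $i$ are cancellative at level $i$. By Minkowski's inequality and \eqref{S2},
\begin{equation}\label{V}
\begin{split}
\Big(\sum_L\|\mathsf V_Lf\|_\omega^2\Big)^{\frac12}&\lesssim\sum_{n,m\ge0}2^{-\frac c2(n+m)}\Big(\sum_i\|(\mathsf H_{i+1}-\mathsf H_i)f\|_\sigma^2+\|\mathsf D_if\|_\sigma^2\Big)^{\frac12}\\
&\lesssim\|f\|_\sigma.
\end{split}
\end{equation}

\subsection{The term with averages}

\begin{lemma}\label{U}
We have $\sum_L\|\mathsf U_Lf\|_\omega^2\lesssim\|f\|_\sigma^2$.
\end{lemma}

\begin{proof}
Fix $2d<\theta<\gamma<2\kappa'$, and let $Q^{(m)}$ denote the $m$-th ancestor of $Q$. By \eqref{S1} and Cauchy--Schwarz, for any numbers $c_I$ and any cube $Q$,
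\begin{equation}\label{CS}
\sum_{L\subset Q}\Big\|\sum_{I\supsetneq L}c_Ib_{I,L}\Big\|_\omega^2\lesssim\sum_{I\subset Q}\mathsf a(I)\sigma(I)c_I^2+\sum_{m\ge1}2^{-\gamma m}\sigma(Q^{(m)})c_{Q^{(m)}}^2.
\end{equation}

Call $F$ a \emph{stopping cube} if $\sigma(F^{(m)})\le2^{\theta m}\sigma(F)$ for all its ancestors. Let $\mathcal C_F$ consist of the cubes for which $F$ is the smallest stopping cube containing them, and put $\mathcal C_F'=\mathcal C_F\setminus\{F\}$. For $L\in\mathcal C_F$,
\begin{equation}\label{three}
\mathsf U_Lf=\av f_F\mathsf R_LT1+\sum_{I\supsetneq F}(\av f_I-\av f_F)b_{I,L}+\sum_{L\subset I\subsetneq F}(\av f_I-\av f_F)b_{I,L}.
\end{equation}

Since $\mathsf R_LT1=\mathsf R_LT\one_F+\sum_{I\supsetneq F}b_{I,L}$, inequalities \eqref{cube} and \eqref{CS} give
\[
\sum_{L\subset F}\|\mathsf R_LT1\|_\omega^2\lesssim\sigma(F).
\]
So the Carleson embedding theorem, on the tree of stopping cubes, controls the first term in \eqref{three}.

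By \eqref{CS}, the second term contributes at most a constant times
\[
\sum_{m\ge1}2^{-(\gamma-\theta)m}\sum_F\sigma(F)|\av f_{F^{(m)}}-\av f_F|^2\le\sum_{m\ge1}m2^{-(\gamma-\theta)m}\|f\|_\sigma^2.
\]

For the third term, let $I\in\mathcal C'_F$ lie $m$ levels below $F$. Then $\sigma(I)<2^{-\theta m}\sigma(F)$, and in particular $\sigma(F)\lesssim\sigma(F\setminus I)$. Hence
\[
\mathsf a(I)\le\frac{\omega(I)\sigma(I)}{\lambda(I)^2}\lesssim2^{-(\theta-2d)m}\frac{\omega(I)\sigma(F\setminus I)}{\lambda(F)^2}\lesssim2^{-(\theta-2d)m}.
\]
Thus $\{\mathsf a(I)\sigma(I)\}_{I\in\mathcal C_F'}$ is a $\sigma$-Carleson sequence, uniformly in $F$. So is $\{\|b_{L,L}\|_\omega^2\}_{L\in\mathcal C_F'}$. Indeed, for $L\subset Q$ in $\mathcal C'_F$ we have
\[
b_{L,L}=\mathsf R_LT\one_Q-\sum_{L\subsetneq I\subset Q}b_{I,L},
\]
and we apply \eqref{cube} and \eqref{CS}, with $c_I$ the indicator of $\{I\in\mathcal C_F':I\subset Q\}$.

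Let $f^F$ be the sum of the ordinary martingale differences of $f$ over the cubes of $\mathcal C_F$. Then $\av f_I-\av f_F=\av{f^F}_I$ for $I\in\mathcal C_F'$. By \eqref{CS} and the Carleson embedding theorem, the third term contributes at most a constant times
\[
\sum_F\sum_{I\in\mathcal C_F'}\big(\mathsf a(I)\sigma(I)+\|b_{I,I}\|_\omega^2\big)\av{f^F}_I^2\lesssim\sum_F\|f^F\|_\sigma^2\le\|f\|_\sigma^2.\qedhere
\]
\end{proof}

\subsection{The polynomial term}

Apply \eqref{split} to $f=v\one_Q$, with $v\in\cP_e$ and $L\subset Q$. Then $\mathsf E_lf=f$. So \eqref{cube}, \eqref{V} and Lemma \ref{U} give
\[
\mathsf M_Q(v)\equiv\sum_{L\subset Q}\|\mathsf A_Lv\|_\omega^2\le C\|v\one_Q\|_\sigma^2.
\]
It remains to deduce that $\sum_Q\|\mathsf A_Qf_Q\|_\omega^2\lesssim\|f\|_\sigma^2$ for every $f$. This is the embedding theorem of Culiuc and Treil \cite{CT}, whose argument we recall.

For $s\in[1,2]$ let $\beta_Q(s)$ be the minimum of $\|(f-v)\one_Q\|_\sigma^2+s\,\mathsf M_Q(v)$ over $v\in\cP_e$, attained at $v_Q(s)$. Then $\beta_Q(s)$ is at least $\|\mathsf A_Qv_Q(s)\|_\omega^2$ plus the sum of $\beta_{Q'}(s)$ over the children $Q'$ of $Q$. Therefore
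\[
\sum_Q\|\mathsf A_Qv_Q(s)\|_\omega^2\le\|f\|_\sigma^2.
\]
Diagonalize $\mathsf M_Q$ in an orthonormal basis $\{u_i\}$ of the image of $\cP_e$ in $L^2(\sigma|_Q)$, with eigenvalues $\mu_i\in[0,C]$. Then $v_Q(s)=\sum_i(1+s\mu_i)^{-1}\av{f,u_i}u_i$. So $\prod_i(1+s\mu_i)\,\mathsf A_Qv_Q(s)$ is a polynomial in $s$ of degree less than $\dim\cP$, and its value at $s=0$ is $\mathsf A_Qf_Q$. Consequently
\[
\|\mathsf A_Qf_Q\|_\omega^2\lesssim\int_1^2\|\mathsf A_Qv_Q(s)\|_\omega^2\,ds.
\]
Summing in $Q$ completes the proof of \eqref{below}, and of Proposition \ref{poly}.

\section{Control of polynomial testing by ball testing}\label{s:control}

We prove Proposition \ref{ind} by induction on the sum of the ranks of $e$ and $e'$, for all values of $C_1$ at once. Normalize so that $\sqrt{A_2}+\mathfrak t+\mathfrak t^*\le1$. By Proposition \ref{poly} and symmetry, it is enough to show $\mathfrak p\lesssim1$.

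Constant test functions are covered by $\mathfrak t$. This settles the case where both ranks equal one. So fix a nonconstant $v\in\cP_e$, and put
\[
dW=v^2\,d\sigma,\qquad s=\delta/\nu\le\tfrac12.
\]

\subsection{Balls on which $v$ is nearly constant}

By \eqref{osc} there is $C_2$ such that $|v(y)-v(x)|\le C_2[v]_{x,t}$ whenever $t\ge\Phi(x)$ and $\rho(x,y)\le100t$. Define
\[
\Phi_1(y)=\sup\Big\{\Big(t-\frac{\rho(x,y)}{100}\Big)_+:\ t\ge\Phi(x),\ |v(x)|>(C_2+1)[v]_{x,t}\Big\},
\]
with $\sup\emptyset=0$. If a pair $(x,t)$ contributes a positive number, then $|v(y)|\ge[v]_{x,t}\gtrsim[v]_{y,t}$. Since $[v]_{y,t}\to\infty$ as $t\to\infty$, the function $\Phi_1$ is finite, and hence admissible. Moreover
\begin{align}
[v]_{y,\Phi_1(y)}&\lesssim|v(y)|&&\text{if }\Phi_1(y)>0,\label{big}\\
|v(y)|&\lesssim[v]_{y,t}&&\text{if }t\ge\max(\Phi(y),\Phi_1(y)).\label{small}
\end{align}
For \eqref{small}, note that the pair $(y,2t)$ cannot occur in the supremum.

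\begin{lemma}\label{easy}
If $B=B(z,r)$ and $\max(\Phi(z),\Phi_1(z))\ge r/10$, then
\[
\|\one_BT(v\one_{5B})\|_\omega^2\lesssim W(5B).
\]
\end{lemma}

\begin{proof}
If $\Phi(z)\ge r/10$, the operator $\one_BT\one_{5B}$ is annular. Otherwise $\Phi_1\ge r/20$ on $5B$, and \eqref{big} and \eqref{osc} give
\[
[v]_{z,r}+\sup_{5B}|v|\lesssim\inf_{5B}|v|.
\]
Write
\[
T(v\one_{5B})(x)=v(x)T\one_{5B}(x)+\int_{5B}k(x,y)(v(y)-v(x))\,d\sigma(y).
\]
The first term is controlled by $\mathfrak t$. Where $k\ne0$ we have $|v(y)-v(x)|\lesssim(\rho(x,y)/r)^\delta[v]_{z,r}$. So the second term is controlled by a geometric series of annular operators.
\end{proof}

From now on fix a ball $B=B(z,r)$ with $\max(\Phi(z),\Phi_1(z))<r/10$. Let $\sigma'$ and $\omega'$ be the restrictions of the measures to $5B$, and let $\pi'$ be their product off the diagonal. We use parameters $0<\eta<1$ and $\Lambda\gg1$, to be chosen at the end. Dependence on them is always indicated.

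\subsection{The stopping time}

For each $t\in2^{\mathbb Z}$ with $t\le10r$, choose a maximal $t$-separated subset of
\[
\{y\in5B:\ \max(\Phi(y),\Phi_1(y))\le4t\},
\]
and take the balls of radius $t$ about its points. This gives a finite family $\cQ$ of balls $Q=B(z_Q,t_Q)$. Write $\widehat Q=110Q$ and $[v]_Q=[v]_{z_Q,t_Q}$. The balls $\widehat Q$ of any one radius have bounded overlap. By \eqref{small}, $|v|\lesssim[v]_Q$ on $\widehat Q$. Define
\[
\alpha_Q^2=\frac1{\lambda(Q)^2}\iint_{3Q\times3Q}\Big(\frac{|v(y)|}{[v]_Q}\Big)^{2s}d\pi'(x,y)\lesssim1.
\]

To deal with point masses, put $Z_Q=\{u\}$ if there is a point $u\in\widehat Q$ with
\[
\sigma'(3\widehat Q\setminus\{u\})<\eta\,\sigma'(\{u\}).
\]
There is at most one such point. If there is none, put $Z_Q=\emptyset$.

We have no Carleson estimate for the numbers $\alpha_Q$ with respect to $\sigma$. The key fact is that they are summable with respect to $W$.

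\begin{lemma}\label{key}
The function $G=\sum_{Q\in\cQ}\alpha_Q\one_{\widehat Q\setminus Z_Q}$ satisfies $\int_{5B}G\,dW\le C_\eta W(5B)$.
\end{lemma}

\begin{proof}
With the convention $0/0=0$, set
\[
m_Q(h)=\frac1{\sigma'(3\widehat Q)}\int_{\widehat Q}|h|\,d\sigma',\qquad m'_Q(h)=\frac1{\sigma'(3\widehat Q\setminus Z_Q)}\int_{\widehat Q\setminus Z_Q}|h|\,d\sigma',
\]
and
\[
\mathcal Mh=\max_Qm_Q(h)\one_{\widehat Q}+\max_{Q:\,Z_Q\ne\emptyset}m'_Q(h)\one_{\widehat Q\setminus Z_Q}.
\]
Both maximal operators are of weak type $(1,1)$ for $\sigma'$, with constant one. For the first this is the Vitali covering lemma.

For the second, the covering lemma again selects disjoint balls $\widehat Q_i$ such that each relevant $\widehat Q$ lies in some $3\widehat Q_i$. Let $Z_Q=\{u\}$ and $Z_{Q_i}=\{u_i\}$. If $u_i\in\widehat Q$ then $u=u_i$, since otherwise
\[
\sigma'(\{u\})<\eta\,\sigma'(\{u_i\})<\eta^2\sigma'(\{u\}).
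\]
So $\widehat Q\setminus Z_Q\subset3\widehat Q_i\setminus Z_{Q_i}$, and the weak type bound follows. By interpolation, $\mathcal M$ is bounded on $L^2(\sigma')$.

If $x\in3Q\setminus Z_Q$, then $\sigma'(3\widehat Q)\le(1+\eta^{-1})\sigma'(3\widehat Q\setminus\{x\})$. So H\"older's inequality gives, for every $x\in3Q$, whether in $Z_Q$ or not,
\[
\int_{3Q\setminus\{x\}}|v|^{2s}d\sigma'\le C_\eta\big(m_Q(v)+m_Q'(v)\big)^{2s}\sigma'(3\widehat Q\setminus\{x\}).
\]
Integrating against $\omega'$ and using $A_2$, we get
\[
\alpha_Q\le C_\eta\big(\mathcal Mv(y)/[v]_Q\big)^s,\qquad y\in\widehat Q\setminus Z_Q.
\]

Fix $y$, and let $t$ be the smallest radius $t_Q$ with $y\in\widehat Q$. Then $|v(y)|\lesssim[v]_{y,t}$. By \eqref{P2}, $[v]_Q\gtrsim(t_Q/t)^\delta|v(y)|$ whenever $y\in\widehat Q$. Summing a geometric series gives $G|v|^s\le C_\eta(\mathcal Mv)^s$. Hence
\[
\int_{5B}G\,dW\le C_\eta\int(\mathcal Mv)^s|v|^{2-s}d\sigma'\le C_\eta W(5B).\qedhere
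\]
\end{proof}

We stop when the accumulated sum of the $\alpha_Q$ exceeds $\Lambda$. Precisely, let
\[
\Phi_2(y)=\sup\Big\{\Big(t-\frac{\rho(x,y)}{100}\Big)_+:\ \sum_{Q:\ x\in3Q,\ t_Q\ge t}\alpha_Q>\Lambda\Big\}.
\]
This function is admissible. Each radius contributes a bounded amount to the sum. So $\Phi_2\le r/10$ once $\Lambda$ is large, and
\begin{equation}\label{stop}
\sum_{Q:\ x\in3Q,\ 4t_Q>\Phi_2(x)}\alpha_Q\le\Lambda+C,\qquad x\in X.
\end{equation}
Now put
\[
\Phi'=\max\big\{\Phi,\ \Phi_1,\ \Phi_2,\ (\rho(\cdot,z)-3r)/100\big\}.
\]
Let $S$ be the operator $T-T_{\Phi'}$, acting from $L^2(\sigma')$ to $L^2(\omega')$. It is a model operator for $\Phi'$, with the same evaluations $e$ and $e'$.

\subsection{Lowering the rank}

\begin{lemma}\label{lower}
We have $\|S\|\le C_\Lambda$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem there are functionals $w_y$ on $\cP_e$ with
\[
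w_y(v)=1,\qquad|w_y(u)|\lesssim\frac{[u]_{y,\Phi'(y)}}{[v]_{y,\Phi'(y)}}\quad(u\in\cP_e).
\]
We may take $w_y$ constant on each cell of a countable Borel partition subordinate to the Whitney balls of $\Phi'$. Define
\[
\widetilde e_y(p)=e_y(p)-v(y)\,w_y(e(p)).
\]
By \eqref{small}, $\widetilde e$ is a $\Phi'$-evaluation, with a constant independent of $v$, $B$, $\eta$ and $\Lambda$. The function $\widetilde e(p)$ depends only on $e(p)$, and it vanishes identically when $e(p)=v$. So $\widetilde e$ has smaller rank than $e$.

Let $\widetilde S$ be the model operator obtained from $S$ by replacing $e$ with $\widetilde e$. Let $E(x,y)$ be the kernel of $S-\widetilde S$. Suppose $x,y\in5B$ and $E(x,y)\ne0$, and write $R=\rho(x,y)$ and $t=\Phi'(y)$. Then $t\le1.01R$. By \eqref{K1}, the right half of \eqref{P2}, \eqref{small}, and finally the left half of \eqref{P2},
\[
\lambda(x,R)|E(x,y)|\lesssim\Big(\frac tR\Big)^\delta\frac{|v(y)|}{[v]_{y,t}}\lesssim\Big(\frac tR\Big)^\delta\Big(\frac{|v(y)|}{[v]_{y,t}}\Big)^s\lesssim\Big(\frac{|v(y)|}{[v]_{y,R}}\Big)^s.
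\]

There is $Q\in\cQ$ with $y\in Q$ and $t_Q\le R<2t_Q$. It satisfies $x\in3Q$, and $\Phi_2<4t_Q$ on $3Q$. Let $\cQ'$ be the set of balls that arise in this way. Using the Hilbert--Schmidt bound on each square $3Q\times3Q$, and then Cauchy--Schwarz and \eqref{stop}, we get
\[
|\av{(S-\widetilde S)f,g}|\lesssim\sum_{Q\in\cQ'}\alpha_Q\|f\one_{3Q}\|_{\sigma'}\|g\one_{3Q}\|_{\omega'}\lesssim\Lambda\|f\|_{\sigma'}\|g\|_{\omega'}.
\]
Together with Lemma \ref{local}, this shows that $\mathfrak t(\widetilde S)+\mathfrak t^*(\widetilde S)\lesssim\Lambda$. The induction hypothesis gives $\|\widetilde S\|\lesssim\Lambda$, and hence $\|S\|\lesssim\Lambda$.
\end{proof}

\subsection{Completion of the proof}

On $B$ we have $T(v\one_{5B})=Sv+T_{\Phi'}(v\one_{5B})$. Lemma \ref{lower} bounds the first term. For the second we use \eqref{whit}, with those Whitney balls $B_i=B(x_i,t_i)$ of $\Phi'$ that meet $B$.

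Since $\Phi'\le0.11r$ on $B$, these balls have $t_i\le r/9$ and $5B_i\subset2B$. So one of $\Phi$, $\Phi_1$, $\Phi_2$ is at least $t_i$ at $x_i$. In the first two cases Lemma \ref{easy} applies to $B_i$.

Suppose then that $\Phi_2(x_i)\ge t_i$, and let $y\in5B_i$. Then $\Phi_2(y)>t_i/2$. So there are $x$ and $t>t_i/2$ such that $\rho(x,y)<100t$ and the sum in the definition of $\Phi_2$ exceeds $\Lambda$. Every $Q$ in that sum has $y\in\widehat Q$ and $5B_i\subset3\widehat Q$. Hence either $G(y)>\Lambda$, or $Z_Q=\{y\}$ for one of these $Q$. In the latter case
\[
\sigma(5B_i\setminus\{y\})<\eta\,\sigma(\{y\}),
\]
which can happen for at most one $y\in5B_i$. Let $c_i=v(y)$ if there is such a point, and $c_i=0$ if there is not. Then $c_i^2\sigma(5B_i)\le2W(5B_i)$, and
\[
\|(v-c_i)\one_{5B_i}\|_\sigma^2\le2W(5B_i\cap\{G>\Lambda\})+2\eta W(5B_i).
\]
Testing $c_i$ with $\mathfrak t$ and $v-c_i$ with $\mathfrak p$, we obtain
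\[
\|\one_{B_i}T(v\one_{5B_i})\|_\omega^2\lesssim W(5B_i)+\mathfrak p^2\big(W(5B_i\cap\{G>\Lambda\})+\eta W(5B_i)\big).
\]

Now sum in $i$, using bounded overlap, Chebyshev's inequality and Lemma \ref{key}. This gives
\[
\|\one_BT(v\one_{5B})\|_\omega^2\le\Big[C_\Lambda+C\Big(\eta+\frac{C_\eta}\Lambda\Big)\mathfrak p^2\Big]W(5B).
\]
The same bound holds for the balls of Lemma \ref{easy} and for constant $v$. Choose $\eta$ small and then $\Lambda$ large, and take the supremum over $v$ and $B$. We get $\mathfrak p^2\le C+\frac12\mathfrak p^2$. Since $\mathfrak p$ is finite, $\mathfrak p\lesssim1$. This proves Proposition \ref{ind}, and with it Theorem \ref{main}.

\section{Proof of Theorem \ref{examples}}\label{s:examples}

In each case $P_{x,y}$ is obtained by applying a linear Taylor operator at $x$ in the first variable and one at $y$ in the second. To check \eqref{K2} in the second variable, apply the operator at $x$ first. What remains is a function of $y$ with the same bounds as $K$. Its expansions at $y$ and at $y'$ both approximate it on $B(y,r)$, so they are close to each other. The first variable is handled in the same way. It is enough to do this for small $r/R$, since for $r\approx R$ inequality \eqref{K2} follows from \eqref{K1}.

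\subsection{Homogeneous groups}

Fix $N>\mathsf Q$. Let $\cP$ be the space of polynomials of homogeneous degree at most $N$, with $[p]_{x,r}=\osc_{B(x,r)}p$. This space is invariant under left translations and dilations \cite[Chapter 1]{FS}. So \eqref{P2} follows from the equivalence of norms on $\cP/\R$.

Let $P_{x,y}$ be the left Taylor polynomial of $K$ of homogeneous degree $N$ in each variable. After we translate both variables and dilate by $R$, the function $R^{\mathsf Q-\alpha}K$ is bounded in $C^\infty$ on a fixed neighborhood of the origin. Taylor's formula now gives \eqref{K1} and \eqref{K2}, with $\kappa=N$.

\subsection{Carnot--Carath\'eodory manifolds}

By compactness, \eqref{ann} and the last sentence of Section \ref{s:proof}, it is enough to show that $K$ is a Taylor kernel on a small coordinate neighborhood in $\R^n$. Let $m$ be the step of the vector fields, so that $\rho(x,y)^m\lesssim|x-y|\lesssim\rho(x,y)$.

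We use the scaling maps of Nagel, Stein and Wainger \cite{NSW} (see also \cite{St}). The volume is doubling. There is a fixed ball $U$ about $0\in\R^n$ with the following property. For each $y$ and each small $r$ there are commutators $Z_1,\dots,Z_n$ of lengths $d_j\ge1$ such that
\[
\Theta(u)=\Theta_{y,r}(u)=\exp\Big(\sum_ju_jr^{d_j}Z_j\Big)y
\]
is a diffeomorphism on $U$, with $B(y,cr)\subset\Theta(U)\subset B(y,Cr)$. The pullbacks of the fields $rY_i$ are bounded in $C^\infty(U)$ and satisfy H\"ormander's condition, uniformly in $y$ and $r$.

\emph{The polynomial system.} Let $p$ be an ordinary polynomial of degree at most $D$, and let $|p|$ be the size of its nonconstant coefficients. The set $\Theta(U)$ contains a Euclidean ball of radius $cr^m$, so $\osc_U(p\circ\Theta)\gtrsim r^{mD}|p|$. On the other hand, the form of $\Theta$ gives $|\partial^\beta(p\circ\Theta)|\lesssim_\beta r^{|\beta|}|p|$ for $\beta\ne0$. Let $p^\Theta$ be the Taylor polynomial of $p\circ\Theta$ of degree $mD$ at $0$. Then for every $l$,
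\begin{equation}\label{nearpoly}
\|p\circ\Theta-p^\Theta\|_{C^l(U)}\le C_{l,D}\,r\,\osc_U(p\circ\Theta).
\end{equation}
Thus, for small $r$, the derivatives of $p\circ\Theta$ on $U$ are controlled by its oscillation on any fixed smaller ball. This gives \eqref{P2} for $[p]_{y,r}=\osc_{B(y,r)}p$ and $r\le r_0(D)$. For $r>r_0$ put $[p]_{y,r}=(r/r_0)[p]_{y,r_0}$. So the polynomials of any fixed degree form a polynomial system.

\emph{Polynomial charts.} We claim that for each $y$ and each small $r$ there is a polynomial map $q:\R^n\to\R^n$, of bounded degree, such that $q\circ\Theta$ is bounded in $C^\infty$ and has Jacobian $\gtrsim1$ at $0$.

Fix $D$ with $\binom{D+n}n>\binom{mD+n-1}{n-1}$. Let $V$ be any space of dimension $\binom{D+n}{n}$ consisting of polynomials of degree at most $mD$. Suppose the differentials of its members had maximal rank $k<n$. Near a point of maximal rank, all members would be functions of $k$ of them. Restriction to a suitable affine $k$-plane would then be injective on $V$, contradicting the choice of $D$. So the rank is $n$ on a dense set. By compactness of the Grassmannian, $V$ contains $n$ polynomials, bounded by one on $U$, whose Jacobian is $\gtrsim1$ at some point $u^0$ of a prescribed small ball about $0$.

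By \eqref{nearpoly}, the map $p\mapsto p^\Theta$ is injective for small $r$, and we apply the last statement to its range. We obtain a polynomial map $\mathbf p$ of degree at most $D$, bounded on $\Theta(U)$, such that $\mathbf p\circ\Theta$ has Jacobian $\gtrsim1$ at $u^0$.

Let $\psi=\exp(\sum_ju_j^0r^{d_j}Z_j)$. In the coordinates $u$ this is a uniformly smooth local diffeomorphism taking $0$ to $u^0$. In the original coordinates, all derivatives of $\mathbf p\circ\psi$ are $O(r^{-mD})$. Let $q$ be its Taylor polynomial of degree $mD$ at $y$. Then $q-\mathbf p\circ\psi=O(r)$ on $\Theta(U)$, and the two maps have the same differential at $y$. Together with \eqref{nearpoly} for $q$, this proves the claim. So $q$ is a chart on a ball $B(y,c'r)$, uniformly equivalent there to $\Theta^{-1}$.

\emph{The expansions.} By \cite{NS} there is $\widetilde\rho\approx\rho$, smooth off the diagonal, with $|Y_x^\beta Y_y^\gamma\widetilde\rho|\lesssim\rho^{1-|\beta|-|\gamma|}$. A dyadic partition of unity in $\widetilde\rho$ gives $K=\sum_jK_j$, where $K_j$ is supported in $\{\rho\approx2^{-j}\}$ and obeys the same estimates as $K$.

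For each $j$, partition the neighborhood into finitely many Borel sets of diameter a small multiple of $2^{-j}$. Attach to each set a chart $q$ with $r=2^{-j}$. In these charts $K_j$ has all derivatives $O(\lambda(x,2^{-j})^{-1})$. Fix an integer $N>d$. Let $P_{x,y}$ be the sum over $j$ of the Taylor polynomials of $K_j$ at $(x,y)$, of degree $N$ in each variable, computed in the charts attached to $x$ and $y$. Only boundedly many $j$ contribute, and the result has degree at most $NmD$ in each of the original variables. Taylor's formula gives \eqref{K1} and \eqref{K2}, with $\kappa=N$.

\subsection{Measurable coefficients}

Fix an integer $N$ with $\kappa\equiv2N-\frac12>n$, and put $b_j=\kappa-2j$. Let $\mathcal H_b$ be the space with norm given by
\[
\|u\|_b^2=\int(|u|^2+|x|^2|\nabla u|^2)|x|^{-2b-n}dx.
\]
On $|x|^{b+i\xi}$ times a spherical harmonic of degree $l$, the operator $|x|^2\Delta$ acts as multiplication by $(b+i\xi-l)(b+i\xi+l+n-2)$. For $b=b_j$ with $j<N$, this has modulus comparable to $1+\xi^2+l^2$. So $\Delta$ is an isomorphism from $\mathcal H_{b_j}$ onto the dual of $\mathcal H_{2-n-b_j}$. By a Neumann series, if $\epsilon_n$ is small,
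\begin{equation}\label{iso}
\cL:\mathcal H_{b_j}\to\mathcal H_{2-n-b_j}^*\quad\text{is an isomorphism for }0\le j<N.
\end{equation}
The target space contains $L^2(|x|^{-2b_{j+1}-n}dx)$. Since $C_c^\infty(\R^n)\subset\mathcal H_{2-n-b_j}$, the resulting equations hold across the origin.

The hypothesis on $A$ is invariant under translations and dilations, so we may work on $B(0,1)$. Fix $\chi\in C_c^\infty(B(0,\frac12))$ equal to one on $B(0,\frac14)$. By Caccioppoli's inequality, the norm of $[\cL,\chi]u$ in the target space of \eqref{iso} is $\lesssim\sup_{B(0,1)}(|u|+|\cL u|)$. We also use the local boundedness and H\"older estimates of De Giorgi, Nash and Moser \cite[Theorems 8.17 and 8.22]{GT}.

\emph{The polynomial system.} Let $\cP$ consist of the functions $p$ on $\R^n$ such that $p_j=\cL^jp\in H^1_{\mathrm{loc}}$ for $j<N$, $\cL^Np=0$, and $\int_{|x|>1}p_j^2|x|^{-2b_j-n}dx<\infty$ for $j<N$. Put
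\[
[p]_{y,r}=\osc_{B(y,r)}p+\sum_{1\le j<N}r^{2j}\sup_{B(y,r)}|p_j|.
\]
The right half of \eqref{P2} follows from the H\"older estimate. For the left half, subtract a constant so that $p(0)=0$. The functions $(1-\chi)p_j$ lie in $\mathcal H_{b_j}$, and
\[
\cL((1-\chi)p_j)=(1-\chi)p_{j+1}-[\cL,\chi]p_j.
\]
By \eqref{iso} and downward induction on $j$, their norms are $\lesssim[p]_{0,1}$. Local boundedness then gives $[p]_{0,2}\lesssim[p]_{0,1}$, which we iterate. This bound and the H\"older estimate also make the unit ball of $\|\cdot\|_{0,1}$ totally bounded. So $\cP$ is finite dimensional.

\emph{The expansions.} Suppose that $u_j=\cL^ju$, $0\le j\le N$, are continuous and bounded by one on the closed unit ball. Put $w_N=\chi u_N$. Using \eqref{iso}, solve successively
\[
\cL w_j=w_{j+1}+[\cL,\chi]u_j,\qquad\|w_j\|_{b_j}\lesssim1,\qquad j=N-1,\dots,0.
\]
Then $\Pi_0u\equiv\chi u-w_0$ satisfies $\cL^j\Pi_0u=\chi u_j-w_j$, so $\Pi_0u\in\cP$. Local boundedness on the balls $B(x,|x|/2)$ gives $|w_j(x)|\lesssim|x|^{b_j}$ for small $|x|$. Hence
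\[
\|\Pi_0u\|_{0,1}\lesssim1,\qquad r^{2j}\sup_{B(0,r)}|\cL^j(u-\Pi_0u)|\lesssim r^\kappa\quad(j<N,\ r\text{ small}).
\]
By the injectivity in \eqref{iso}, $\Pi_0u$ does not depend on the cutoff or on the scale. Define $\Pi_y$ by translation. The Neumann series behind \eqref{iso} is strongly continuous under translations of $A$, so $\Pi_yu$ is continuous in $y$.

The Gaussian bounds $|\partial_t^kh_t(x,y)|\lesssim_k t^{-k-n/2}e^{-c|x-y|^2/t}$ (see \cite{Da}) give
\[
|\cL_x^i\cL_y^jK(x,y)|\lesssim|x-y|^{\alpha-n-2i-2j}.
\]
Each coordinate of $\Pi_xu$ is a bounded linear functional of the continuous functions $u_0,\dots,u_N$, and so is given by integration against measures. Therefore $\Pi_x$, acting in the first variable, commutes with $\cL$ and $\Pi_y$ acting in the second. It follows that $P_{x,y}=(\Pi_x\otimes\Pi_y)K$ is well defined. It is separately continuous, and hence Borel. The estimates above give \eqref{K1} and \eqref{K2}. This completes the proof of Theorem \ref{examples}.

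\end{document}
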